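\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Rc}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\z}{\zeta}
\newcommand{\na}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\gs}{g^\sharp}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Uniqueness with vorticity up to a singular boundary]{Uniqueness for two dimensional ideal flow on singular domains with vorticity up to the boundary}
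\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that weak solutions of the two dimensional Euler equations with bounded vorticity of one sign are unique in any curvilinear polygon with angles in $(0,2\pi]$, and in any bounded convex domain. The same holds outside a curvilinear polygon, a $C^{1,1}$ arc or a convex set, under Lacave's sign condition on the circulation. Nothing is assumed on the vorticity near the boundary: it may be discontinuous there and flow past the corners, where the velocity can be infinite. For vorticity of both signs, we show that uniqueness in a curvilinear polygon lasts at least until the leading coefficient of the velocity vanishes at a corner of angle larger than $\pi/2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The velocity $u$ and the pressure $p$ of an ideal incompressible fluid in a planar domain $\Omega$ obey the Euler equations
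\begin{equation}\label{euler}
\pd_t u+u\cdot\na u+\na p=0,\qquad \diver u=0,\qquad u\cdot \hat n|_{\pd\Omega}=0,\qquad u|_{t=0}=u_0 ,
\end{equation}
and the vorticity $\om=\curl u=\pd_1u_2-\pd_2u_1$ is carried by the flow:
\begin{equation}\label{transport}
\pd_t\om+u\cdot\na\om=0 .
\end{equation}
In a smooth domain, solutions with bounded vorticity exist and are unique by the theorem of Yudovich \cite{Y}. Uniqueness comes from the fact that $u$ is Lipschitz up to a logarithm. This survives at corners of angle at most $\pi/2$, and so does the theorem \cite{BDT,LMW,DT}. At a corner of angle $\alpha>\pi/2$, the velocity behaves in general like $r^{\pi/\alpha-1}$, where $r$ is the distance to the vertex. It is then only H\"older continuous, and it is unbounded if $\alpha>\pi$.

Lacave \cite{L} obtained uniqueness inside and outside a set with finitely many corners of angle larger than $\pi/2$, for an initial vorticity which has one sign and vanishes (or is constant) near the boundary. He showed that the vorticity then keeps away from the singularities. Lacave and Zlato\v s \cite{LZ} removed the sign condition when all angles are less than $\pi$, and Han and Zlato\v s \cite{HZ1} extended this to a class containing all bounded convex domains. For non-negative solutions, Han and Zlato\v s \cite{HZ2} treated a large class of bounded Lipschitz domains, with possibly infinitely many corners of any angle. In all these works the initial vorticity is constant near the singular part of the boundary.

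Two results of Agrawal and Nahmod go beyond this assumption. In \cite{AN2} they allow any bounded vorticity in some domains without corners, such as $C^{1,s}$ domains with $s>1/2$ and convex $C^{1,s}$ domains with $s>0$. In \cite{AN1} they consider an infinite wedge of angle in $(\pi/2,\pi)$, with a non-negative vorticity supported on one side of the bisector, so that it moves away from the vertex. They point out that the argument does not give global uniqueness in a bounded domain, where the vorticity comes back to the corner. To our knowledge, no uniqueness theorem was available for a general vorticity arriving at a corner of angle larger than $\pi/2$; see \cite[\S1.2]{Guo} for a recent account.

\emph{In this article we remove from the theorems of \cite{L} both the assumption on the vorticity near the boundary and the restriction to angles larger than $\pi/2$. We also allow infinitely many corners.}

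\medskip

Throughout, $\Omega$ is either a bounded simply connected domain, or an \emph{exterior domain}, that is, a domain whose complement is compact, connected and not reduced to a point. Conditions at infinity concern the second case only. A field $v\in L^2_{\rm loc}(\overline\Omega)$ is divergence free and tangent to the boundary in the weak sense if
\begin{equation}\label{imperm}
\int_\Omega v\cdot\na f=0\quad\text{for all } f\in H^1_{\rm loc}(\Omega)\text{ such that $\na f\in L^2(\Omega)$ has bounded support.}
\end{equation}
Our initial data are such that
\begin{equation}\label{data}
\begin{gathered}
u_0\in L^2_{\rm loc}(\overline\Omega)\text{ satisfies \eqref{imperm}},\qquad u_0\to0\text{ at infinity},\\
\om_0:=\curl u_0\in L^\infty(\Omega)\text{ has bounded support}.
\end{gathered}
\end{equation}
The support of $\om_0$ may contain all of $\pd\Omega$. A \emph{global weak solution} is a field
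\[
u\in L^\infty_{\rm loc}([0,\infty);L^2_{\rm loc}(\overline\Omega)),\qquad \curl u\in L^\infty(\R^+;L^1\cap L^\infty(\Omega)),
\]
such that for a.e.\ $t$, $u(t)$ satisfies \eqref{imperm} and tends to zero at infinity, and such that
\begin{equation}\label{weak}
\int_0^\infty\!\!\int_\Omega\big(u\cdot\pd_t\varphi+(u\otimes u):\na\varphi\big)=-\int_\Omega u_0\cdot\varphi(0)
\end{equation}
for all divergence free $\varphi\in C_c^\infty([0,\infty)\times\Omega)$. Global weak solutions were constructed by G\'erard-Varet and Lacave \cite{GL1,GL2}, and only uniqueness is discussed here.

We describe our domains through the Schwarz--Christoffel formula. Let $\D$ be the unit disk and $\T=\pd\D$. If $\Omega$ is bounded, let $S$ map $\D$ conformally onto $\Omega$, and set $\iota=0$. If $\Omega$ is exterior, let $S$ map $\D\setminus\{0\}$ conformally onto $\Omega$ with a pole at $0$, and set $\iota=1$. Let $J=|S'|^2$. We call $\Omega$ \emph{admissible} if there is a finite signed measure $\mu=\mu^+-\mu^-$ on $\T$ with the following two properties, where $\mu_\z:=\mu(\{\z\})$.
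\begin{itemize}
\item[(H1)] We have $-2\le\mu_\z<2$ for all $\z\in\T$, and for some $c_0>0$,
\[
J(z)=c_0|z|^{-4\iota}\exp\Big(-\int_\T\ln|z-\z|\,d\mu(\z)\Big).
\]
\item[(H2)] The function $z\mapsto\int_\T\ln|z-\z|\,d\mu^-(\z)$ is bounded near each point $\z_0$ with $\mu_{\z_0}\ge1$.
\end{itemize}
Condition (H1) expresses that $\pd\Omega$ has finite total curvature. An atom of $\mu$ is a corner of angle $\pi(1-\mu_\z/2)$. Condition (H2) only concerns the corners of angle at most $\pi/2$. By Proposition \ref{examples}, the following domains are admissible:
\begin{itemize}
\item bounded or exterior \emph{curvilinear polygons}: the boundary is a closed chain of finitely many regular $C^{1,1}$ arcs, meeting at angles in $(0,2\pi]$. The two sides of a slit are counted separately, so the exterior of a $C^{1,1}$ Jordan arc is included;
\item all bounded convex domains, and all exterior domains with convex complement.
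\end{itemize}

\begin{theorem}\label{main1}
Let $\Omega$ be a bounded admissible domain and let $u_0$ satisfy \eqref{data}. If $\om_0\ge0$, or if $\om_0\le0$, then any two global weak solutions with initial datum $u_0$ coincide.
\end{theorem}

In an exterior domain, the circulation $\gamma_0$ around the obstacle is defined by requiring that $\gamma_0+\int\om_0$ be the counter-clockwise circulation of $u_0$ on large circles. We put
\[
\Gamma=-\gamma_0-\int_\Omega\om_0\quad\text{if $\Omega$ is exterior},\qquad \Gamma=0\quad\text{if $\Omega$ is bounded}.
\]
The sign conditions in the next statement are those of \cite{L}.

\begin{theorem}\label{main2}
Let $\Omega$ be an admissible exterior domain and let $u_0$ satisfy \eqref{data}. If $\om_0\ge0$ and $\Gamma\ge0$, or if $\om_0\le0$ and $\Gamma\le0$, then any two global weak solutions with initial datum $u_0$ coincide.
\end{theorem}

In a curvilinear polygon, the sign of the vorticity matters only through one number for each corner $S(\z)$ of angle $\alpha>\pi/2$, namely
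\begin{equation}\label{coef}
a_\z(t)=\frac1{2\pi}\Big(\Gamma+\int_\Omega\frac{1-|S^{-1}(x)|^2}{|S^{-1}(x)-\z|^2}\,\om(t,x)\,dx\Big).
\end{equation}
Up to a fixed factor, this is the coefficient of the term $r^{\pi/\alpha-1}$ in the velocity. It is continuous in time.

\begin{theorem}\label{main3}
Let $\Omega$ be a bounded or exterior curvilinear polygon, let $u_0$ satisfy \eqref{data}, and let $u$ be a global weak solution. Assume that on some interval $[0,T]$:
\begin{itemize}
\item $a_\z$ does not vanish, for each corner of angle in $(\pi,2\pi]$;
\item $a_\z$ changes sign at most finitely many times, for each corner of angle in $(\pi/2,\pi)$.
\end{itemize}
Then every global weak solution with initial datum $u_0$ equals $u$ on $[0,T]$.
\end{theorem}

The second condition means that $[0,T]$ splits into finitely many intervals on which $a_\z\ge0$ or $a_\z\le0$. In particular, uniqueness holds for short time for all data \eqref{data} outside finitely many hyperplanes. It holds globally when the negative part of $\om_0$ is small compared to the positive part and $\Gamma\ge0$, and also when the circulation is large (Corollary \ref{both}).

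\medskip

Here is the idea of the proof. A particle which passes a corner at distance $y$ from $\T$ is stretched by a negative power of $y$, which is too much for the argument of Yudovich. However, under the sign conditions, the fluid runs along the boundary in one direction only. We therefore measure the difference of two solutions with a weight which is of order $y^{-|\mu_\z|}$ just before the corner and $y^{|\mu_\z|}$ just after it. The decrease of the weight pays for the stretching. Singular integrals are bounded for such a weight when $|\mu_\z|<1$, that is, for angles between $\pi/2$ and $3\pi/2$. Smaller angles need no weight. At larger angles we truncate the weight, and close to the vertex we use an anisotropic norm aligned with the velocity.

Several ingredients come from earlier work. The lower bound on the stream function given by the sign conditions is due to Lacave \cite{L} and was refined in \cite{HZ2}. The transfer of the problem to the disk is the method of \cite{LMW}, and formulas like (H1) are used in \cite{HZ1,HZ2}. Agrawal and Nahmod \cite{AN1} exploited the one-way motion at a corner, and the sign of the coefficient \eqref{coef}, through a time-dependent weight in a Lagrangian energy; in \cite{AN2} they used a distance adapted to the boundary. Weights which are monotone along a flow are classical for dispersive and wave equations (Kato's smoothing effect, Alinhac's ghost weight). Equation \eqref{eqF} below is a form of the impulse formulation of Kuz'min and Oseledets.

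Section \ref{s2} writes the problem on the disk. In Section \ref{s3} we regularize the velocity of one solution and compute how it stretches vectors. Section \ref{s4} constructs the weight, and Section \ref{s5} proves the three theorems. The proofs of three auxiliary statements are postponed to Section \ref{s6}. Section \ref{s7} contains a consequence for vorticities of both signs and lists what is left open.

\section{Conformal mapping and Biot--Savart law}\label{s2}

We write $z=re^{i\theta}$, $z^\perp=(-z_2,z_1)$, $\na^\perp=(-\pd_2,\pd_1)$, and
\[
y=y(z)=1-|z|,\qquad d_\delta(z,w)=\max(|z-w|,\delta).
\]
The notation $A\approx B$ means that $A/B$ is bounded above and below by positive constants. We often use that
\begin{equation}\label{radial}
|r\z-\z'|\ge\tfrac12|\z-\z'|\qquad(\z,\z'\in\T,\ 0\le r\le1).
\end{equation}

\subsection{Conformal mapping}

\begin{proposition}\label{examples}
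Bounded convex domains, exterior domains with convex complement, and curvilinear polygons are admissible. For a curvilinear polygon with corners $S(\z_j)$ of angles $\alpha_j$, one can take
\begin{equation}\label{polygon}
\mu=\sum_j2\Big(1-\frac{\alpha_j}\pi\Big)\delta_{\z_j}+\varpi\,d\theta,\qquad |\varpi(\z)|\le C+C\prod_j|\z-\z_j|^{-\mu_{\z_j}/2}.
\end{equation}
\end{proposition}

\begin{proof}
In the two convex cases, it is classical that $\operatorname{Re}(1+zS''/S')$ is positive if $\iota=0$ and negative if $\iota=1$. By the Herglotz formula,
\[
1+\frac{zS''(z)}{S'(z)}=\frac14\int_\T\frac{\z+z}{\z-z}\,d\mu(\z),
\]
with $\mu\ge0$ of mass $4$, respectively $\mu\le0$ of mass $-4$. Integration gives the formula in (H1). In the first case $\mu_\z<2$ because $J$ is integrable. In the second case $\mu_\z\ge-2$ by the distortion estimate $|S'|\ge cy$. Condition (H2) is trivial in both cases.

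For polygons we use Warschawski's theorem \cite[Theorem 3.9]{P}: if two Dini-smooth boundary arcs meet at $S(\z)$ with angle $\alpha\in(0,2\pi]$, possibly $\alpha=\pi$, then $S'(z)(z-\z)^{1-\alpha/\pi}$ is continuous and non-zero in $\overline\D$ near $\z$. Hence
\[
f(z)=z^{2\iota}S'(z)\prod_j(1-\bar\z_jz)^{1-\alpha_j/\pi}
\]
is holomorphic in $\D$, and continuous and zero-free on $\overline\D$. Between two corners, the continuous periodic function $v(\theta)=\arg f(e^{i\theta})$ differs from the angle of the tangent to $\pd\Omega$ by an affine function. The curvature is bounded, so $v$ is absolutely continuous and $|v'|\le C(1+|S'|)$. The Schwarz formula, integrated by parts, reads
\[
\ln|f(z)|=\ln|f(0)|-\frac1\pi\int_0^{2\pi}\ln|z-e^{i\theta}|\,v'(\theta)\,d\theta .
\]
This gives (H1) and \eqref{polygon} with $\varpi=2v'/\pi$. Since $\varpi\in L^p(\T)$ for some $p>1$, the logarithmic potential of $|\varpi|\,d\theta$ is bounded, and (H2) follows.
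\end{proof}

For a finite measure $\nu\ge0$ on $\T$ and $\delta\ge0$, set
\[
W^\nu_\delta(z)=\exp\Big(-\int_\T\ln d_\delta(z,\z)\,d\nu(\z)\Big).
\]

\begin{lemma}\label{jensen}
If all atoms of $\nu$ have mass less than $2$, then
\[
\int_{B(z,\varrho)}W_0^\nu\le C\varrho^2\,W_\varrho^\nu(z)\qquad(z\in\overline\D,\ 0<\varrho\le4).
\]
If they all have mass less than $1$, then $W_0^\nu\in L^1(\T)$.
\end{lemma}

\begin{proof}
By compactness, there are $\varrho_0>0$ and $s<2$ (respectively $s<1$) such that every disk of radius $2\varrho_0$ has mass at most $s$. Let $\varrho\le\varrho_0$ and $w\in B(z,\varrho)$. For $\z\notin B(z,2\varrho)$ we have $|w-\z|\ge d_\varrho(z,\z)/2$. Therefore, by Jensen's inequality,
\[
\frac{W_0^\nu(w)}{W_\varrho^\nu(z)}\le C\exp\int_{B(z,2\varrho)}\ln\frac{3\varrho}{|w-\z|}\,d\nu(\z)\le C\int\Big(\frac{3\varrho}{|w-\z|}\Big)^{s}d\bar\nu(\z),
\]
where $\bar\nu$ is the normalized restriction of $\nu$ to $B(z,2\varrho)$. (If this restriction is zero, the ratio is bounded.) Integrating in $w$, over the disk or over its intersection with $\T$, and using a finite covering, we get both claims.
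\end{proof}

From now on $\Omega$ is admissible. We introduce the finite sets
\[
\Ac=\{\z:\mu_\z\ge1\},\qquad \Rc=\{\z:\mu_\z\le-1\},
\]
which correspond to angles at most $\pi/2$ and at least $3\pi/2$. Let $\mu_0$ be the restriction of $\mu$ to $\T\setminus(\Ac\cup\Rc)$, and let
\[
g=W_0^{\mu_0^+},\qquad g_\delta=W_\delta^{\mu_0^+}.
\]
The largest atom of $|\mu_0|$ has mass less than $1$. As $(W_0^\nu)^p=W_0^{p\nu}$, Lemma \ref{jensen} gives
\begin{equation}\label{integ}
W_0^{\mu^+}\in L^{p}(\D)\ \text{ and }\ g\in L^{2p}(\D)\ \text{ for some }p>1,\qquad g\in L^1(\T).
\end{equation}
We fix $r_0\in(0,1/4)$ so that the disks $B(\z,2r_0)$, $\z\in\Ac$, are disjoint and the bound in (H2) holds on them. We set $U=\D\cap\bigcup_{\z\in\Ac}B(\z,r_0)$.

\subsection{Biot--Savart law and properties of weak solutions}

The Green function of $-\Delta$ in the disk is
\[
G(z,w)=\frac1{2\pi}\ln\frac{|1-z\bar w|}{|z-w|}=\frac1{4\pi}\ln\Big(1+\frac{(1-|z|^2)(1-|w|^2)}{|z-w|^2}\Big).
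\]
Given a global weak solution $u$, we set $b=DS^T\,(u\circ S)$, and we keep the letter $\om$ for $\om\circ S$. Then $\diver b=0$ and $\curl b=J\om$.

\begin{proposition}\label{basic}
After a modification on a null set of times, $\om$ is weak-$*$ continuous in time with values in $L^\infty$, and the following holds.
\begin{enumerate}
\item[(i)] $b=-\na^\perp\psi$, where $\psi(t,z)=\int_\D G(z,w)(J\om)(t,w)\,dw+\Gamma G(z,0)$.
\item[(ii)] If $\Omega$ is exterior and $T>0$, then $\om(t)$ vanishes in a fixed neighborhood of $z=0$ for $t\le T$.
\item[(iii)] $\pd_t(J\om)+\diver(b\om)=0$ in the sense of distributions in $(0,\infty)\times\D$, and $\om(0)=\om_0$.
\item[(iv)] For a.e.\ $t$, $\|\om^\pm(t)\|_{L^1(\Omega)}=\|\om_0^\pm\|_{L^1(\Omega)}$ and $\|\om^\pm(t)\|_{L^\infty}\le\|\om_0^\pm\|_{L^\infty}$.
\end{enumerate}
\end{proposition}

For the domains and data of \cite{L}, this is contained in \cite[Section 2]{L}. We give a proof in our setting in Section \ref{s6}. Two consequences will be used. First, by (H1) and (ii),
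\begin{equation}\label{source}
J|\om|\le CW_0^{\mu^+}=Cg\prod_{\z\in\Ac}|z-\z|^{-\mu_\z}\qquad\text{on }[0,T]\times\D .
\end{equation}
Second, if $\om_0^+\not\equiv0$, choose $\delta>0$ with $\|\om_0^+\|_{L^\infty}\int_{\{y<\delta\}}J\le\frac12\|\om_0^+\|_{L^1(\Omega)}$. Then (iv) gives
\begin{equation}\label{moment}
\int_\D y\,J\om^+(t)\,dz\ge c_+:=\frac\delta2\|\om_0^+\|_{L^1(\Omega)}>0\qquad\text{for a.e. }t .
\end{equation}

\section{Stretching by a regularized flow}\label{s3}

We fix a global weak solution $u$ and a compact time interval $I\subset[0,\infty)$. The parameter $\e>0$ is always taken small enough, and
\[
L=\ln(1/\e).
\]
The positive constants $C,c$ may depend on $\Omega$, on $I$ and on the solutions under study, but never on $\e$. The aim is a Gronwall inequality with rate $CL$ and with an error of order $\e^c$.

\subsection{The regularized velocity}

We replace $G$ by
\[
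G_\e(z,w)=\frac1{4\pi}\ln\frac{|1-z\bar w|^2+\e^2}{|z-w|^2+\e^2}=(1-|z|^2)H_\e(z,w),
\]
where
\begin{equation}\label{H}
H_\e(z,w)=\frac1{4\pi}\int_0^1\frac{(1-|w|^2)\,ds}{|z-w|^2+\e^2+s(1-|z|^2)(1-|w|^2)}\ \ge\ \frac{y(w)}{24\pi}.
\end{equation}
We define
\[
\psi_\e=\int_\D G_\e(\cdot,w)(J\om)(w)\,dw+\Gamma G(\cdot,0),\qquad b_\e=-\na^\perp\psi_\e,\qquad h=\frac{\psi_\e}{1-|z|^2},
\]
so that
\begin{equation}\label{split}
b_\e=2h\,z^\perp-(1-|z|^2)\na^\perp h .
\end{equation}
The sign of $h$ gives the direction of the flow along the boundary. In the disk, particles move with the velocity $b/J$. We approximate it by
\[
V=\frac{b_\e}{J_\e},\qquad J_\e(z)=c_0|z|^{-4\iota}\prod_{\z\in\Ac}|z-\z|^{-\mu_\z}\ \exp\Big(-\int_{\T\setminus\Ac}\ln d_\e(z,\z)\,d\mu(\z)\Big).
\]
Note that $J_\e=J$ where $y\ge\e$, and that $J/J_\e\le g/g_\e$ everywhere. Finally we set
\[
\gs(z)=\int_\T\frac{g(\z)}{d_\e(z,\z)}\,|d\z| .
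\]
Since $g\ge c$, we have
\begin{equation}\label{glow}
\gs\ge c\ln\frac2{\max(y,\e)} .
\end{equation}

\begin{lemma}\label{velocity}
The following estimates hold for $t\in I$.
\begin{enumerate}
\item[(a)] For $1/2\le|z|<1$,
\[
|\na b_\e|+|\na h|+|b_\e|\Big(1+\sum_{\z\in\Ac}\frac1{|z-\z|}\Big)+g_\e\le C(LJ_\e+\gs).
\]
\item[(b)] In $\overline\D$, outside any fixed neighborhood of $\Ac$, we have $|b-b_\e|\le C\e^c$. If moreover $|z|\ge1/2$, then $|b_\e|+|h|\le C$ and $|\pd_tb_\e|\le CL$.
\item[(c)] There is $q>2$ such that $\|b-JV\|_{L^q(U)}\le C\e^c$.
\item[(d)] For each $\e$, $V$ is Lipschitz on $I\times\overline\D$ and tangent to $\T$. On any fixed compact subset of $\D$, $|V|+|\na V|\le CL$.
\end{enumerate}
\end{lemma}

The proof is in Section \ref{s6}. By (b), $b$ is continuous in $(t,z)$ up to $\T$, away from $\Ac\cup\{0\}$. The coefficient \eqref{coef} equals $b(t,\z)\cdot\z^\perp$, so it is continuous in time.

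\subsection{An anisotropic norm at the large corners}

For $\z\in\Rc$ let
\[
\rho_\z=L^{-1/|\mu_\z|},\qquad B_\z=\D\cap B(\z,\rho_\z).
\]
For small $\e$, these sets are disjoint and $\rho_\z>\e$. Until the end of Section \ref{s5a} we assume that
\begin{equation}\label{nondeg}
|b_\e|\ge c\quad\text{on }I\times B_\z,\qquad\text{for all }\z\in\Rc .
\end{equation}
On $B_\z$ we use the frame $\tau=b_\e/|b_\e|$, $n=\tau^\perp$, and write $F_\tau$, $F_n$ for the components of a vector $F$. We set
\[
\lambda=\Big(\frac{\rho_\z}{d_\e(z,\z)}\Big)^{|\mu_\z|},\qquad N=N(F)=\lambda^{-1}F_\tau^2+\lambda F_n^2\qquad\text{on }B_\z,
\]
and $\lambda=1$, $N=|F|^2$ outside these sets. For each $\e$, the coefficients of the quadratic form $N$ are Lipschitz in $(t,z)$. We have $\lambda\ge1$ and $|F|^2\le\lambda N$. On $B_\z$ we have $\lambda J_\e\le C\rho_\z^{|\mu_\z|}g_\e=Cg_\e/L$. By Lemma \ref{velocity}(a), it follows that
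\begin{equation}\label{lamJ}
L\lambda J_\e\le C(LJ_\e+\gs)\qquad\text{for }|z|\ge1/2 .
\end{equation}
The main part of the stretching is measured by
\[
k(z)=\int_\T\frac{d|\mu_0|(\z)}{d_\e(z,\z)}+\sum_{\z\in\Rc}\frac{|\mu_\z|}{d_{\rho_\z}(z,\z)} .
\]
It is essential that $k$ appears with the constant $1$ in the next lemma. We write $D_t=\pd_t+V\cdot\na$.

\begin{lemma}\label{stretch}
Assume that, along almost every trajectory of $V$, the vector field $F$ solves
\begin{equation}\label{eqF}
D_tF=(F\cdot\na)V-F\diver V+Q .
\end{equation}
Then, almost everywhere,
\begin{equation}\label{ineqN}
D_tN+N\diver V+L\lambda N\le\Sigma\,N+2(\lambda N)^{1/2}|Q|,
\end{equation}
where, for some constant $C_1$,
\[
\Sigma=\frac{|b_\e|k+C_1(LJ_\e+\gs)}{J_\e}\quad\text{if }|z|\ge\tfrac12,\qquad \Sigma=C_1L\quad\text{if }|z|<\tfrac12 .
\]
\end{lemma}

\begin{proof}
The contribution of $Q$ to $D_tN$ is $2F\cdot Q$ outside the sets $B_\z$, and $2\lambda^{-1}F_\tau Q_\tau+2\lambda F_nQ_n$ on them. It is at most $2(\lambda N)^{1/2}|Q|$, and we omit it below. For $|z|<1/2$ the result follows from Lemma \ref{velocity}(d).

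Let $|z|\ge1/2$. We call \emph{harmless} a term bounded by $C(LJ_\e+\gs)N$. By \eqref{lamJ}, $L\lambda J_\e N$ is harmless. With $\xi=\na\ln J_\e$, we have $J_\e\diver V=-b_\e\cdot\xi$ and
\[
J_\e D_tF=(F\cdot\na)b_\e+(b_\e\cdot\xi)F-(F\cdot\xi)b_\e .
\]

Outside the sets $B_\z$, this gives
\[
J_\e(D_tN+N\diver V)=2F\cdot(F\cdot\na)b_\e+\xi\cdot\big(|F|^2b_\e-2(F\cdot b_\e)F\big).
\]
The last vector has length $|b_\e||F|^2$. Moreover $|\xi|\le k+C+2\sum_{\z\in\Ac}|z-\z|^{-1}$ in this region. By Lemma \ref{velocity}(a), the right hand side is at most $|b_\e|kN$ plus harmless terms.

On $B_\z$ we have $J_\e D_t\tau=\Theta n$ and $J_\e D_tn=-\Theta\tau$, where
\[
\Theta=n\cdot\pd_\tau b_\e+\Theta',\qquad \Theta'=J_\e\,\frac{n\cdot\pd_tb_\e}{|b_\e|}.
\]
By \eqref{nondeg} and Lemma \ref{velocity}(b), $|\Theta'|\le CLJ_\e$. We compute
\begin{align*}
J_\e D_tF_\tau&=(\tau\cdot\pd_\tau b_\e)F_\tau+(\tau\cdot\pd_nb_\e+\Theta)F_n-|b_\e|\xi_nF_n,\\
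J_\e D_tF_n&=-\Theta'F_\tau+(n\cdot\pd_nb_\e)F_n+|b_\e|\xi_\tau F_n .
\end{align*}
The term $(n\cdot\pd_\tau b_\e)F_\tau$ has cancelled in the second line, which is the reason for the choice of the frame. Write $\xi=\xi^0+\xi^1$ with
\[
\xi^0=|\mu_\z|\na\ln d_\e(\cdot,\z)=-\na\ln\lambda .
\]
Then $J_\e D_t\ln\lambda=-|b_\e|\xi^0_\tau$. Using $2|F_\tau F_n|\le N$, we find
\begin{align*}
J_\e(D_tN+N\diver V)={}&|b_\e|\Big(\xi^1_\tau\,(\lambda F_n^2-\lambda^{-1}F_\tau^2)-\lambda^{-1}\xi_n\,2F_\tau F_n\Big)\\
&+O\big((|\na b_\e|+L\lambda J_\e)N\big).
\end{align*}
The last term is harmless. Since $(\lambda F_n^2-\lambda^{-1}F_\tau^2)^2+(2F_\tau F_n)^2=N^2$, the first term is at most $|b_\e|(|\xi^1|+|\xi^0|/\lambda)N$. As $|\mu_\z|\ge1$, we have $\lambda\ge\rho_\z/d_\e(z,\z)$, hence $|\xi^0|/\lambda\le|\mu_\z|/\rho_\z$. This is exactly the contribution of $\z$ to $k$ on $B_\z$. Thus $|\xi^1|+|\xi^0|/\lambda\le k+C$, and \eqref{ineqN} follows.
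\end{proof}

\section{A Liapounov weight}\label{s4}

We look for a weight $m(z)>0$ such that
\begin{equation}\label{liap}
V\cdot\na\ln m+\Sigma\le CL\qquad\text{a.e. on }I\times\D ,
\end{equation}
and for which the Dirichlet problem is well behaved in the norm $\|F\|_m=(\int_\D m|F|^2)^{1/2}$.

\subsection{Construction of the weight}

The weight depends on a number $M>0$ and on a Borel function $\varsigma:\T\to\{-1,1\}$, both independent of $\e$. The function $\varsigma$ will be the direction of the flow. \emph{From now on $C$ and $c$ may depend on $M$, but the numbered constants $C_1,C_2,C_3$ do not.} Let
\[
\nu=|\mu_0|+Mg\,d\theta,\qquad \nu_*=\nu+\frac12\sum_{\z\in\Rc}\delta_\z .
\]
The measure $\nu_*$ is finite by \eqref{integ}. Its atoms have mass less than $1$, and none of them lies in $\Ac$. Fix $0<\beta'<1-2/q$, with $q$ from Lemma \ref{velocity}(c). We can choose $\eta,\beta\in(0,1)$ such that:
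\begin{itemize}
\item every closed arc of length $2\eta$ has $\nu_*$-mass at most $\beta$ and contains at most one point of $\Rc$;
\item every closed arc of length $4\eta$ centered at a point of $\Ac$ has $\nu_*$-mass at most $\beta'$.
\end{itemize}
Let $U'$ be the set of $z\in U$ whose argument is within $\eta$ of that of a point of $\Ac$.

A weight which decreases along the circle has to increase again somewhere. We let it do so where the velocity is bounded. Define
\[
E=\Big\{\z\in\T:\int_\T\ln\frac2{|\z-\z'|}\,d|\mu|(\z')\le n_0\Big\}.
\]
By Chebyshev's inequality we can fix $n_0$ so that $|\T\setminus E|\le\eta/2$. The set $E$ is at positive distance from $\Ac$. By \eqref{radial} and Lemma \ref{velocity}(b),
\begin{equation}\label{onE}
J_\e\ge c\quad\text{and}\quad|h|\le C\qquad\text{if }e^{i\theta}\in E,\ r\ge1/2 .
\end{equation}
For $\z\in\T$, let $E_\z^\pm$ be the intersections of $E$ with the two arcs of length $\eta$ which have $\z$ as an endpoint, and let
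\[
\varphi_\z=\frac{\mathbf 1_{E_\z^+}}{2|E_\z^+|}+\frac{\mathbf 1_{E_\z^-}}{2|E_\z^-|}.
\]
Then $\int_\T\varphi_\z=1$ and $\varphi_\z\le\eta^{-1}\mathbf 1_E$ a.e. For $\z=e^{i\theta_0}$ and $\e\le\delta\le1$, we set
\[
\ell_{\z,\delta}(re^{i\theta})=\int_{\theta_0}^\theta\Big(\Lambda_\delta(r)\varphi_\z(e^{is})-\frac1{d_\delta(re^{is},\z)}\Big)ds,\qquad \Lambda_\delta(r)=\int_{-\pi}^\pi\frac{ds}{d_\delta(re^{is},1)} .
\]
This function is $2\pi$-periodic in $\theta$. Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi(r)=0$ for $r\le1/4$ and $\chi(r)=1$ for $r\ge1/2$. The weight is defined by
\begin{equation}\label{defm}
\ln m=\chi(r)\Big(\int_\T\varsigma(\z)\,\ell_{\z,\e}\,d\nu(\z)+\sum_{\z\in\Rc}\varsigma(\z)|\mu_\z|\,\ell_{\z,\rho_\z}\Big).
\end{equation}
For each $\e$, $\ln m$ is Lipschitz on $\overline\D$.

\begin{lemma}\label{elem}
We have $\Lambda_\delta(r)\le C\ln(2/\max(y,\delta))$. Let $r,r'\in[1/4,1)$, $x=\theta-\theta_0\in[-\pi,\pi]$, and $\ell=\ell_{\z,\delta}$. If $|x|>\eta$, then $|\ell|+|\na\ell|\le C$. In all cases,
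\begin{gather*}
|\ell|\le\ln\frac1{\max(y,\delta)}+C,\qquad |\na\ell|\le\frac{C_2}y+C\ln\frac2y,\\
|\ell(re^{i\theta})-\ell(r'e^{i\theta})|\le\Big|\ln\frac{1-r}{1-r'}\Big|+C,
\end{gather*}
where $C_2$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $Y=\max(y,\delta)$ and $\Phi(x)=\int_0^xds/d_\delta(re^{is},1)$. For $0\le s\le\pi$ we have
\[
d_\delta(re^{is},1)\ge\max(Y,s/\pi),\qquad |d_\delta(re^{is},1)-s|\le2Y+s^2 .
\]
So the integrand differs from $1/(s+Y)$ by $O((Y+s^2)/(s+Y)^2)$. For $0\le x\le\pi$ it follows, with absolute constants, that
\[
\Phi(x)=\ln(1+x/Y)+O(1),\qquad |\pd_r\Phi(x)|\le\int_0^\pi\frac{ds}{d_\delta(re^{is},1)^2}=O(1/Y).
\]
In particular $\Lambda_\delta=2\Phi(\pi)=2\ln(1/Y)+O(1)$.

Let $x\ge0$; the case $x\le0$ is the same up to a sign. Then
\[
\ell=\vartheta\,\Phi(\pi)-\Phi(x),\qquad \vartheta=2\int_{\theta_0}^{\theta}\varphi_\z(e^{is})\,ds\in[0,1],
\]
and $\vartheta$ does not depend on $r$. If $x>\eta$, then $\vartheta=1$ and $\ell=\int_x^\pi ds/d_\delta(re^{is},1)$, which is bounded together with its gradient. In general, $|\ell|\le\Phi(\pi)$, $|\pd_r\ell|=O(1/Y)$ and $|\pd_\theta\ell|\le1/Y+\Lambda_\delta/\eta$. Finally,
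\[
\ell=\vartheta\ln(1/Y)-\ln(1+x/Y)+O(1).
\]
The derivative of the main part with respect to $\ln(1/Y)$ is $\vartheta-x/(x+Y)\in[-1,1]$. This gives the last inequality.
\end{proof}

We write $m=m_0m_1$, where $m_0$ is given by \eqref{defm} with each $|\mu_\z|$ in the sum replaced by $1/2$. We integrate the bounds of Lemma \ref{elem} in $\z$ and use the choice of $\eta$. This gives
\begin{gather}
|\ln m_0|\le\beta\ln\frac1{\max(y,\e)}+C,\qquad |\na\ln m_0|\le\frac Cy,\label{m0a}\\
|\ln m_0(re^{i\theta})-\ln m_0(r'e^{i\theta})|\le\beta\Big|\ln\frac{1-r}{1-r'}\Big|+C\qquad(r,r'\ge\tfrac12),\label{m0b}\\
|\ln m|\le C\ln\frac2y,\qquad y|\na\ln m|\le3C_2+Cy\ln\frac2y,\qquad m\le Cy^{-\beta'}\ \text{ on }U'.\label{m}
\end{gather}
For the term $3C_2$ we used that an arc of length $2\eta$ has mass at most $3$ for the measure $\nu+\sum_{\Rc}|\mu_\z|\delta_\z$. Since $|\mu_\z|\le2$, we also have
\begin{equation}\label{m1}
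|\ln m_1|\le\max_{\z\in\Rc}\Big(|\mu_\z|-\frac12\Big)\ln\frac1{\rho_\z}+C\le\frac34\ln L+C ,
\end{equation}
with $m_1=1$ if $\Rc$ is empty.

\subsection{Weighted estimates}

\begin{lemma}\label{elliptic}
If $F\in L^2(\D)$, $\phi\in H^1_0(\D)$ and $-\Delta\phi=\diver F$, then $\|\na\phi\|_m\le CL^{3/4}\|F\|_m$.
\end{lemma}

\begin{proof}
By \eqref{m1}, it suffices to show that $\|\na\phi\|_{m_0}\le C\|F\|_{m_0}$. Let $\mathsf I(z)=1/\bar z$. Outside $\D$, extend $\phi$, $F$ and $m_0$ by $-\phi\circ\mathsf I$, $-D\mathsf I^T(F\circ\mathsf I)$ and $m_0\circ\mathsf I$. This doubles the integrals of $|\na\phi|^2$ and $|F|^2$, with or without the weight. For $f\in C_c^\infty(\R^2)$,
\[
\int_{\R^2}(\na\phi+F)\cdot\na f=\int_\D(\na\phi+F)\cdot\na(f-f\circ\mathsf I)=0,
\]
because $f-f\circ\mathsf I\in H_0^1(\D)$. Hence $\na\phi=-\na\Delta^{-1}\diver F$ in $\R^2$. By the theorem of Coifman and Fefferman \cite{CF}, the Calder\'on--Zygmund operator $\na\Delta^{-1}\diver$ is bounded on $L^2(m_0\,dz)$, with a norm controlled in terms of the Muckenhoupt constant
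\[
\sup_{B}\ \frac1{|B|^2}\int_Bm_0\int_Bm_0^{-1},
\]
where $B$ runs over all disks. It remains to bound this quantity uniformly in $\e$.

Let $B$ have radius $\varrho$, and let $\tilde y=\dist(\cdot,\T)$. If $\dist(B,\T)\ge\varrho$, then $\ln m_0$ has bounded oscillation on $B$, since $|\na\ln m_0|\le C/\tilde y$. If $\varrho>1/10$, we use $m_0^{\pm1}\le C(1+\tilde y^{-\beta})$ and $\beta<1$. In the remaining case, $\tilde y\le3\varrho$ on $B$. We move a point of $B$, or its image by $\mathsf I$, radially to the circle $\{y=3\varrho\}$, and then along an arc of length $O(\varrho)$ of this circle. By \eqref{m0b} and \eqref{m0a}, there is a number $c_B$ such that
\[
|\ln m_0-c_B|\le\beta\ln(3\varrho/\tilde y)+C\qquad\text{on }B .
\]
The mean value of $(\varrho/\tilde y)^\beta$ on $B$ is bounded, which ends the proof.
\end{proof}

\begin{lemma}\label{error}
We have $\|b-JV\|_m\le C\e^c$.
\end{lemma}

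\begin{proof}
On $U'$ we use H\"older's inequality, Lemma \ref{velocity}(c) and \eqref{m}. Indeed, $y^{-\beta'}$ belongs to $L^{q/(q-2)}(\D)$.

Outside $U'$, Lemma \ref{velocity}(b), \eqref{m0a} and \eqref{m1} give
\[
|b-JV|\le C\e^c+C\,\frac g{g_\e}\,\mathbf 1_{\{y<\e\}},\qquad m\le CL^{3/4}\max(y,\e)^{-\beta}.
\]
Cover $\{y<\e\}$ by $O(1/\e)$ disks of radius $2\e$ centered on $\T$. On each of them, $g_\e$ is comparable to the value of $g_{2\e}$ at the center. Lemma \ref{jensen} for the measure $2\mu_0^+$ then yields $\int_{\{y<\e\}}(g/g_\e)^2\le C\e$. So the integral of $m|b-JV|^2$ over $\D\setminus U'$ is at most $CL^{3/4}(\e^{2c}+\e^{1-\beta})$.
\end{proof}

\subsection{Variation of the weight along the flow}

For $r\ge1/2$, the definition \eqref{defm} gives
\begin{equation}\label{dtheta}
\pd_\theta\ln m=-\int_\T\frac{\varsigma(\z)\,d\nu(\z)}{d_\e(z,\z)}-\sum_{\z\in\Rc}\frac{\varsigma(\z)|\mu_\z|}{d_{\rho_\z}(z,\z)}+O(L)\,\mathbf 1_E(e^{i\theta}).
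\end{equation}
If $\varsigma\equiv1$, the first two terms add up to $-k-M\gs$.

\begin{lemma}\label{reduce}
There is a constant $C_3$, independent of $M$ and $\varsigma$, with the following property. If for some $y_0>0$ independent of $\e$,
\begin{equation}\label{goal}
2h\,\pd_\theta\ln m+2|h|k+C_3\gs\le CLJ_\e\qquad\text{a.e. on }I\times\{y\le y_0\},
\end{equation}
then \eqref{liap} holds.
\end{lemma}

\begin{proof}
We decrease $y_0$, depending on $M$, so that $y_0\le1/2$ and, by \eqref{m}, $y|\na\ln m|\le3C_2+1$ for $y\le y_0$. We also have $yk\le|\mu|(\T)$. For $y\le y_0$, \eqref{split} therefore gives
\[
b_\e\cdot\na\ln m+|b_\e|k\le2h\,\pd_\theta\ln m+2|h|k+2\big(3C_2+1+|\mu|(\T)\big)|\na h| .
\]
By Lemma \ref{velocity}(a), whose constant does not involve $M$, there is $C_3$ such that
\[
J_\e(V\cdot\na\ln m+\Sigma)\le2h\,\pd_\theta\ln m+2|h|k+C_3(LJ_\e+\gs).
\]
With \eqref{goal}, this proves \eqref{liap} for $y\le y_0$. For $y>y_0$ we have $|\na\ln m|\le C$ and $|V|+\Sigma\le CL$.
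\end{proof}

\section{Uniqueness of weak solutions}\label{s5}

\subsection{The energy estimate}\label{s5a}

The following criterion involves only one of the two solutions.

\begin{proposition}\label{criterion}
Let $u$ and $\tilde u$ be global weak solutions with the same initial datum, and let $I=[t_0,t_1]$. Assume that for some $M$ and $\varsigma$, and all small $\e$, the solution $u$ satisfies \eqref{nondeg} and \eqref{liap}. If $\om(t_0)=\tilde\om(t_0)$, then $u=\tilde u$ on $I$.
\end{proposition}

\begin{proof}
Let $\sigma=\om-\tilde\om$. The two solutions have the same $\Gamma$. By Proposition \ref{basic}, \eqref{integ} and \eqref{source}, we have $b-\tilde b=-\na^\perp\phi$ with $\phi\in H_0^1(\D)$ and $-\Delta\phi=J\sigma$. Moreover,
\begin{equation}\label{diff}
\pd_t(J\sigma)+\diver(VJ\sigma)=\diver Q,\qquad Q=\tilde\om\,\na^\perp\phi-\sigma\,(b-JV),
\end{equation}
and $Q\in L^\infty(I;L^2(\D))$.

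\emph{Step 1: $J\sigma$ as a divergence.} By Lemma \ref{velocity}(d), the flow $X_t$ of $V$, with $X_{t_0}=\mathrm{id}$, consists of bi-Lipschitz maps of $\overline\D$ which preserve $\T$. The map $(t,z)\mapsto(t,X_t(z))$ is bi-Lipschitz too. So the chain rule, the equation $\pd_tDX=DV(X)DX$ and Liouville's formula are valid along almost every trajectory. Let $F$ solve the linear ordinary differential equation \eqref{eqF} along these trajectories, with $F(t_0)=0$. Then $F\in L^\infty(I;L^2(\D))$.

Fix $t\in I$ and $f_0\in C_c^\infty(\D)$, and let $f(s)=f_0\circ X_t\circ X_s^{-1}$. This function is Lipschitz and compactly supported in $\D$. It satisfies $D_sf=0$ and $D_s\na f=-DV^T\na f$. From \eqref{eqF} and \eqref{diff} we get
\[
\frac d{ds}\int_\D F\cdot\na f=\int_\D Q\cdot\na f=-\frac d{ds}\int_\D J\sigma f .
\]
Both $F$ and $\sigma$ vanish at time $t_0$. Hence $J\sigma(t)=\diver F(t)$.

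\emph{Step 2: Gronwall's inequality.} Let
\[
\mathcal E(t)=\int_\D mN(F),\qquad \mathcal D(t)=\int_\D m\lambda N(F)\ \ge\ \|F\|_m^2 .
\]
By Step 1 and Lemmas \ref{elliptic} and \ref{error},
\[
\|Q\|_m\le CL^{3/4}\mathcal D^{1/2}+C\e^c .
\]
The function $\mathcal E$ is absolutely continuous. By Lemma \ref{stretch} and \eqref{liap},
\begin{align*}
\mathcal E'&=\int_\D m\,\big(D_tN+N\diver V+N\,V\cdot\na\ln m\big)\\
&\le CL\mathcal E-L\mathcal D+2\mathcal D^{1/2}\|Q\|_m\ \le\ CL\mathcal E-(L-CL^{3/4})\mathcal D+C\e^{2c}.
\end{align*}
For small $\e$ the term containing $\mathcal D$ is non-positive. As $e^L=1/\e$, we obtain
\[
\mathcal E(t)\le C\e^{\,2c-C(t-t_0)} .
\]

\emph{Step 3: conclusion.} Let $t\in I$ with $t-t_0\le c/C$. Then $\mathcal E(t)\to0$ as $\e\to0$. On a given compact subset of $\D$, $m$ is bounded below uniformly in $\e$ by \eqref{m}, and $N=|F|^2$ for small $\e$. Thus $F(t)\to0$ in $L^2_{\rm loc}(\D)$. Since $J\sigma(t)=\diver F(t)$ does not depend on $\e$, it vanishes. The constants are uniform on $I$, so finitely many repetitions give $\sigma=0$ on $I$. Then $\phi=0$, and $u=\tilde u$ on $I$.
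\end{proof}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}

If $\om_0\equiv0$, the result follows from Proposition \ref{basic}(i) and (iv). Assume that $\om_0\ge0$, $\om_0\not\equiv0$ and $\Gamma\ge0$, and let $I=[0,T]$. By Proposition \ref{basic}(iv), $\om\ge0$. By \eqref{H} and \eqref{moment},
\[
h\ge c_*:=\frac{c_+}{24\pi}>0 .
\]
In particular $|b_\e|=2h\ge2c_*$ on $\T$. Near $\Rc$, $b_\e$ converges uniformly to the continuous field $b$, and $\rho_\z\to0$. This gives \eqref{nondeg}.

We take $\varsigma\equiv1$ and $M=C_3/(2c_*)$. By \eqref{dtheta} and \eqref{onE}, for $r\ge1/2$,
\[
2h\,\pd_\theta\ln m+2hk+C_3\gs\le(C_3-2hM)\gs+CLh\,\mathbf 1_E(e^{i\theta})\le CLJ_\e .
\]
Lemma \ref{reduce} and Proposition \ref{criterion} give uniqueness on $[0,T]$, and $T$ is arbitrary. Under the opposite sign conditions, $h$ is bounded above by a negative constant, and we take $\varsigma\equiv-1$. \qed

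\subsection{Proof of Theorem \ref{main3}}

We split $[0,T]$ into finitely many intervals and treat them one after the other. On such an interval $I$ there are signs $\varsigma_\z$ such that
\[
\varsigma_\z a_\z\ge c\quad\text{if }\mu_\z<0,\qquad \varsigma_\z a_\z\ge0\quad\text{if }0<\mu_\z<1 .
\]
Recall that $a_\z=b(\z)\cdot\z^\perp$, and note that
\[
(1-r^2)\,h(r\z')=\int_r^1b_\e(s\z')\cdot\z'^\perp\,ds\qquad(\z'\in\T).
\]
By Lemma \ref{velocity}(b) and the continuity of $b$, there are $r_1\in(0,1/4)$ and $c_*>0$ such that the closed disks of radius $2r_1$ centered at the atoms of $\mu$ are disjoint, and
\[
\varsigma_\z h\ge c_*\quad\text{and}\quad|b_\e|\ge c_*\qquad\text{on }I\times(\D\cap B(\z,r_1)),\quad\text{if }\mu_\z<0 .
\]
Thus \eqref{nondeg} holds. We take $M=1+C_3/(2c_*)$. We let $\varsigma=\varsigma_\z$ on $\T\cap B(\z,2r_1)$ for each atom with $\mu_\z<1$, and $\varsigma=1$ elsewhere. By \eqref{dtheta},
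\begin{align}
|\pd_\theta\ln m|&\le k+M\gs+CL&&\text{for }r\ge1/2,\label{crude}\\
\varsigma_\z\pd_\theta\ln m&\le-k-M\gs+C+CL\,\mathbf 1_E(e^{i\theta})&&\text{on }B(\z,r_1),\text{ for each such atom.}\label{fine}
\end{align}
We shall also use that, for $0\le s<1$,
\begin{equation}\label{conv}
\int_\T\frac{|\z'-\z|^{-s}}{d_\e(z,\z')}\,|d\z'|\le CL\,d_\e(z,\z)^{-s}.
\end{equation}
This follows by separating the region $|\z'-\z|<d_\e(z,\z)/2$, where $d_\e(z,\z')\ge d_\e(z,\z)/2$, from its complement. The density $\varpi$ in \eqref{polygon} changes $J$, $J_\e$ and $g$ only by factors which are bounded above and below. We now check \eqref{goal} in four regions.

\emph{(1) On $B(\z,r_1)$ with $\mu_\z<0$.} By \eqref{glow}, the additive constant $C$ in \eqref{fine} is at most $\gs$ if $y\le y_0$, with $y_0$ and $\e$ small. The left hand side of \eqref{goal} is then at most
\[
\big(C_3-2c_*(M-1)\big)\gs+CL\,\mathbf 1_E(e^{i\theta})\le CLJ_\e .
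\]

\emph{(2) On $B(\z,r_1)$ with $s=\mu_\z\in(0,1)$.} Let $d=d_\e(z,\z)$. Then $J_\e\approx d^{-s}$ and $|h|\le C$. By \eqref{polygon}, \eqref{conv} and Lemma \ref{velocity}(a),
\[
\gs+|\na h|\le CLd^{-s},\qquad k\le d^{-1}+CLd^{-s}.
\]
Where $\varsigma_\z h\ge0$, \eqref{goal} follows from \eqref{fine}. Next, the kernel estimate \eqref{kerdiff} below gives
\[
|2h(\z)-a_\z|\le|b_\e(\z)-b(\z)|\le C\e^2+C\int_\D\frac{\e^2\,dw}{|w-\z|^{1+s}\,d_\e(\z,w)^2}\le C\e^{1-s}.
\]
Integrating $\na h$ from $\z$ to $z$, we find $\varsigma_\z h(z)\ge-CLd^{1-s}$. So where $\varsigma_\z h<0$, we have $|h|\le C\min(1,Ld^{1-s})$. By \eqref{crude}, the left hand side of \eqref{goal} is there at most
\[
C|h|(d^{-1}+Ld^{-s})+CLd^{-s}\le CLd^{-s}.
\]

\emph{(3) On $B(\z,r_1)$ with $s=\mu_\z\in[1,2)$.} Let $\varrho=|z-\z|$. Then $J_\e\approx\varrho^{-s}$, and $k+\gs\le CL\varrho^{-s/2}$ by \eqref{polygon} and \eqref{conv}. By \eqref{ker} below,
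\[
|h|\le C+C\int_\D\frac{dw}{|w-\z|^s|z-w|}\le C\varrho^{1-s}\ln\frac4\varrho\le C\varrho^{-s/2}.
\]
Now \eqref{goal} follows from \eqref{crude}.

\emph{(4) Outside these disks}, for $r\ge1/2$, we have $J_\e\ge c$, $|h|\le C$ and $k+\gs\le CL$. Again \eqref{crude} suffices.

Lemma \ref{reduce} and Proposition \ref{criterion} conclude the proof. \qed

\section{Technical results}\label{s6}

\subsection{Proof of Proposition \ref{basic}}

Taking $\varphi=\na^\perp f$ in \eqref{weak}, we see that $\om$ solves \eqref{transport} in $\Omega$ with initial datum $\om_0$. This gives the weak-$*$ continuity. It is enough to prove (i) and (ii) for a.e.\ $t$, formula (i) then defining $b$ at the other times.

\emph{Proof of (i).} Let $b^0=-\na^\perp\int G(\cdot,w)(J\om)(w)\,dw$. The function $J\om$ is integrable, and it is in $L^p$ near $\T$ for some $p>1$ by \eqref{integ}. So $b^0$ is square integrable near $\T$ and weakly tangent to $\T$. The same holds for $b$, because \eqref{imperm} is conformally invariant. If $\Omega$ is bounded, $b-b^0$ is curl free, hence a gradient. Being orthogonal to all $L^2$ gradients, it vanishes.

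Let $\Omega$ be exterior. We have $|\na_zG|\le C/|z-w|$. Separating the regions $|w-z|>|z|/2$ and $|w-z|\le|z|/2$, we find for $|z|\le1/4$
\begin{equation}\label{far}
|z|^2|b^0(z)|\le C|z|\,\|\om\|_{L^1(\Omega)}+C\|\om\|_{L^\infty}^{1/2}\Big(\int_{|w|<2|z|}J|\om|\Big)^{1/2},
\end{equation}
which tends to $0$ with $z$. Also $|z|^2|b|\approx|u\circ S|\to0$. The complex conjugate of $b-b^0$ is thus holomorphic in $\D\setminus\{0\}$, with at most a simple pole. Its flux around $0$ vanishes by tangency. So the pole is that of $-\Gamma(t)\na^\perp G(\cdot,0)$ for some real $\Gamma(t)$, and the remainder vanishes as in the bounded case. Since $S$ reverses the orientation of small circles around $0$, the circulation of $u(t)$ on large circles tends to $-\Gamma(t)$.

The function $\Gamma(t)$ is locally bounded, because $u\in L^\infty_{\rm loc}L^2_{\rm loc}$. With \eqref{far}, this gives $|u|\le C_T$ on $[0,T]\times\{|x|\ge R_0\}$, where $R_0$ is so large that $B(0,R_0)$ contains $\pd\Omega$ and the support of $\om_0$. In \eqref{weak} we take $\varphi=\vartheta(t)\na^\perp f_j$, where $f_j(x)=f(x/j)$ and $f$ is a radial cutoff function equal to $1$ on the unit disk. The quadratic term is bounded by $C\int|\vartheta|\sup_{|x|\ge j}|u|^2\,dt$, which tends to $0$ by dominated convergence. On the other hand, $\int u(t)\cdot\na^\perp f_j\to\Gamma(t)$ boundedly, and $\int u_0\cdot\na^\perp f_j\to\Gamma$. Hence $\Gamma(t)=\Gamma$ a.e.

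\emph{Proof of (ii) and (iii).} By interior elliptic regularity, $u\in L^\infty_{\rm loc}([0,\infty);W^{1,2}_{\rm loc}(\Omega))$. By DiPerna and Lions \cite{DL}, bounded solutions of the transport equation with a divergence free field of this regularity are renormalized in $\Omega$, their argument being local. That is, for any Lipschitz function $\Upsilon\ge0$ with $\Upsilon(0)=0$, the function $\Upsilon(\om)$ solves \eqref{transport} in $\Omega$ with datum $\Upsilon(\om_0)$.

Let $\chi_0$ be smooth and non-decreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. We test the equation for $|\om|$ with $\chi_0(|x|-R_0-C_Tt)$. This is allowed, since $\om\in L^\infty L^1$ and $u$ is bounded on the support of this function. We find that $\om(t,x)=0$ for $|x|>R_0+C_Tt$, which is (ii). Then (iii) follows by a change of variables.

\emph{Proof of (iv).} We test $\pd_t(J\Upsilon(\om))+\diver(b\Upsilon(\om))=0$ with $\chi^\delta=\chi_0(y/\delta-1)$. On the circle $|z|=1-y$, the positive function $G(\cdot,w)$ is a monotone function of $|z-w|$. Its total variation is therefore at most twice its maximum:
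\[
\int_0^{2\pi}|\pd_\theta G(z,w)|\,d\theta\le\frac1\pi\ln\frac{y+y(w)}{|y-y(w)|}.
\]
Consequently,
\[
\int_\D|b\cdot\na\chi^\delta|\le C\int_\D(J|\om|)(w)\int_1^2\ln\frac{s+y(w)/\delta}{|s-y(w)/\delta|}\,ds\,dw .
\]
The inner integral is uniformly bounded, and it tends to $0$ with $\delta$ for each $w\in\D$. By dominated convergence, $\int_\Omega\Upsilon(\om(t))=\int_\Omega\Upsilon(\om_0)$ for a.e.\ $t$. The choices $\Upsilon(s)=s^\pm$ and $\Upsilon(s)=(s^\pm-\|\om_0^\pm\|_{L^\infty})^+$ give (iv). \qed

\subsection{Estimates of the kernels}

Let $z,w\in\overline\D$ and $d=d_\e(z,w)$. We claim that
\begin{gather}
|\na_zG_\e|+H_\e\le\frac Cd,\qquad |\na_z^2G_\e|+|\na_z\na_wG_\e|+|\na_zH_\e|\le\frac C{d^2},\label{ker}\\
|\na_z(G-G_\e)|\le\frac{C\e^2}{|z-w|\,d^2}\le\frac{C\e^s}{|z-w|^{1+s}}\qquad(0\le s\le1).\label{kerdiff}
\end{gather}
The bounds on $G_\e$ and $G-G_\e$ follow by differentiating the two logarithms separately, since $|1-z\bar w|\ge|z-w|$. If $y(w)\le2d$, the bounds on $H_\e$ follow from \eqref{H}: the numerator is at most $4d$, the denominator is at least $d^2$, and the $z$-gradient of the denominator is at most $Cd$. If $y(w)>2d$, then $y=y(z)\ge y(w)/2>d$, so
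\[
G_\e\le C\ln(1+8y^2/d^2)\le Cy/d .
\]
Hence $H_\e\le C/d$ and $|\na_zH_\e|\le C|\na_zG_\e|/y+CG_\e/y^2\le C/d^2$.

\subsection{Proof of Lemma \ref{velocity}}

The contributions of $\Gamma G(\cdot,0)$ to $b_\e$ and $h$ are smooth for $1/2\le|z|\le1$. By \eqref{ker}, in this region,
\[
|b_\e|+|h|\le C(1+\mathcal I_1),\qquad|\na b_\e|+|\na h|\le C(1+\mathcal I_2),\qquad \mathcal I_j(z):=\int_\D\frac{(J|\om|)(w)}{d_\e(z,w)^j}\,dw .
\]

\emph{Proof of (b) and (d).} By \eqref{integ} and \eqref{source}, $J\om$ is bounded in $L^p(\D)$, and in $L^{2p}$ away from $\Ac$, with $p>1$. So, away from $\Ac$, $\mathcal I_1$ is bounded and \eqref{kerdiff} with a small $s$ gives $|b-b_\e|\le C\e^s$. It follows that $b\om$ is bounded away from $\Ac$; here we use Proposition \ref{basic}(ii) near $0$ if $\iota=1$. It is also bounded in $L^1(\D)$.

The function $\na_zG_\e(z,\cdot)$ is smooth on $\overline\D$ and vanishes on $\T$. We multiply it by $\chi^\delta$, use it as a test function in Proposition \ref{basic}(iii), and let $\delta\to0$. This shows that $b_\e$ is Lipschitz in time, with
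\[
|\pd_tb_\e(z)|\le C\int_\D\frac{|b\om|(w)}{d_\e(z,w)^2}\,dw .
\]
The right hand side is at most $C\e^{-2}$ everywhere, and at most $CL$ away from $\Ac$. This proves (b).

The function $1/J_\e$ is Lipschitz on $\overline\D$, because $\mu_\z\ge1$ on $\Ac$. If $\iota=1$, then $J^{-1}\na^\perp G(\cdot,0)$ is smooth at $0$. By \eqref{split}, $V$ is tangent to $\T$. On compact subsets of $\D$, $J\om$ is bounded and so $\mathcal I_2\le CL$. This proves (d).

\emph{Proof of (a).} First, let $\z$ belong to the arc of length $\max(y,\e)$ centered at $z/|z|$. Then $d_\e(z,\z)\le2\max(y,\e)$, and $|\z-\z'|\le3d_\e(z,\z')$ for all $\z'\in\T$. So $g(\z)\ge cg_\e(z)$, and integration over this arc gives $g_\e\le C\gs$.

Next, let $z\in U\cap B(\z,r_0)$ with $\z\in\Ac$. By (H2),
\begin{equation}\label{JU}
J_\e(z)\approx|z-\z|^{-\mu_\z}g_\e(z).
\end{equation}
Let $\varrho$ run over the $O(L)$ numbers $\e,2\e,4\e,\dots$ not exceeding $4$. By \eqref{source} and Lemma \ref{jensen},
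\[
\mathcal I_j(z)\le C\sum_\varrho\varrho^{2-j}\,W_\varrho^{\mu^+}(z)\le Cg_\e(z)\sum_\varrho\varrho^{2-j}\,d_\varrho(z,\z)^{-\mu_\z}.
\]
As $\mu_\z\ge1$, each term of the last sum is at most $|z-\z|^{2-j-\mu_\z}$ for $j=1,2$. Since $|z-\z|J_\e\ge c$, we obtain
\begin{equation}\label{acute}
|b_\e|\le CL|z-\z|J_\e,\qquad|\na b_\e|+|\na h|\le CLJ_\e .
\end{equation}
This proves (a) on $U$.

Finally, let $z\notin U$ with $|z|\ge1/2$. In view of (b) and \eqref{glow}, only $\mathcal I_2$ has to be estimated. The points $w$ within $r_0/2$ of $\Ac$ contribute at most $C$. If $y>\e$, then $J(w)\le CJ(z)=CJ_\e(z)$ on $B(z,y/2)$, and this disk contributes at most $CLJ_\e(z)$. For all the other points $w=(1-s)\z$, with $\z\in\T$, we have $d_\e(z,w)\ge y/2$. Hence
\[
s\le y+|z-w|\le3d_\e(z,w),\qquad d_\e(z,\z)\le d_\e(z,w)+s\le4d_\e(z,w).
\]
Moreover $(J|\om|)(w)\le Cg(w)\le Cg(\z)$, by \eqref{source} and \eqref{radial}. These points contribute at most
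\[
C\int_\T g(\z)\int_0^1\frac{ds}{(d_\e(z,\z)+s)^2}\,|d\z|\le C\gs(z).
\]

\emph{Proof of (c).} We have $J\om\in L^p(\D)$ with $p>1$. Young's inequality and \eqref{kerdiff}, with $s$ small, give $\|b-b_\e\|_{L^{q_1}(\D)}\le C\e^s$ for some $q_1>2$. Next, $b_\e-JV$ vanishes where $y\ge\e$. On $U\cap B(\z,r_0)$, \eqref{JU} and \eqref{acute} give
\[
|b_\e-JV|\le CL|z-\z|(J_\e+J)\le CL|z-\z|^{1-\mu_\z}g .
\]
The last function is $CL\,W_0^{\nu'}$ with $\nu'=(\mu_\z-1)\delta_\z+\mu_0^+$. All atoms of $\nu'$ have mass less than $1$, so $W_0^{\nu'}\in L^{q_2}(\D)$ for some $q_2>2$, by Lemma \ref{jensen}. For $2<q<\min(q_1,q_2)$, H\"older's inequality on $\{y<\e\}$ gives
\[
\|b_\e-JV\|_{L^q(U)}\le CL\,\e^{1/q-1/q_2},
\]
and (c) follows. \qed

\section{Final remarks and comments}\label{s7}

\subsection{Global uniqueness for vorticities of both signs}

In a curvilinear polygon, the sign conditions of Theorems \ref{main1} and \ref{main2} can be relaxed. Let $c_+$ be as in \eqref{moment}, with $c_+=0$ if $\om_0^+\equiv0$. It depends only on $\Omega$ and on the $L^1$ and $L^\infty$ norms of $\om_0^+$.

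\begin{corollary}\label{both}
Let $\Omega$ be a bounded or exterior curvilinear polygon. There is a constant $C_\Omega$ such that the global weak solution is unique for all data \eqref{data} which satisfy
\[
C_\Omega\big(\|\om_0^-\|_{L^1(\Omega)}+\|\om_0^-\|_{L^\infty}\big)<\Gamma+\frac{c_+}2 .
\]
The same holds with all signs reversed. In particular, in the exterior case, any bounded initial vorticity with bounded support gives a unique solution as soon as $|\gamma_0|$ is large enough.
\end{corollary}

\begin{proof}
Let $\z$ correspond to a corner of angle larger than $\pi/2$. The kernel $(1-|w|^2)/|w-\z|^2$ lies between $y(w)/2$ and $2/|w-\z|$. Since $\mu_\z<1$, the function $J(w)/|w-\z|$ is integrable near $\z$. By \eqref{moment} and Proposition \ref{basic}(iv),
\[
2\pi a_\z(t)\ge\Gamma+\frac{c_+}2-C_\Omega\big(\|\om_0^-\|_{L^1(\Omega)}+\|\om_0^-\|_{L^\infty}\big)>0
\]
for a.e.\ $t$, hence for all $t$ by continuity. Theorem \ref{main3} applies for every $T$.
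\end{proof}

\subsection{What is left open}

We do not prove uniqueness for every bounded vorticity. The weight depends on the direction of the flow at each corner, and it has to be replaced when this direction changes. In a curvilinear polygon, the proof of Theorem \ref{main3} shows that two solutions can separate at a time $t_*$ only in two situations. Either $a_\z(t_*)=0$ at a corner of angle larger than $\pi$, or $a_\z$ changes sign infinitely often just after $t_*$ at a corner of angle in $(\pi/2,\pi)$. We do not know whether separation can actually occur.

The finiteness of the total curvature is used throughout the construction of the weight. The classes of domains in \cite{HZ1,HZ2,AN2} contain boundaries of infinite total curvature, and for those our theorems give nothing new. Outward cusps and domains with several boundary components are not treated either.

\end{document}
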